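\documentclass{amsart}
\usepackage{amssymb, mathrsfs, amsthm, amsmath}

\title[Canonical heights and the root discriminant]{A lower bound for canonical heights on Drinfeld modules, with the optimal power of the root discriminant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Disc}{\mathscr{D}}
\newcommand{\rd}{\operatorname{rd}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\xx}{\mathbf{x}}
\newcommand{\yy}{\mathbf{y}}
\newcommand{\hh}{\hat{h}_\phi}
\renewcommand{\epsilon}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\begin{abstract}
Let $\phi$ be a Drinfeld $A$-module of rank $r$ over a finite extension $L$ of the fraction field of $A$, and let $D\geq q$ bound the root discriminant of $L$. We prove that every non-torsion $x\in\phi(L)$ satisfies
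\[\hh(x)\geq \frac{\epsilon}{D^{r(r+1)}(\log D)^r}\max\{1, h(j_\phi), \deg(\Disc_{\phi/L})\},\]
where $\epsilon>0$ depends only on $A$ and $r$. For fixed $L$ this is a conjecture of Ingram, who proved it for modules with a bounded number of bad places. We also show that no exponent smaller than $r(r+1)$ is valid for all $A$: over $\FF_q[T]$ the bound fails with the exponent $\frac{q-1}{q+3}r(r+1)$.
\end{abstract}
\maketitle

\section{Introduction}
\label{sec:intro}

Fix a smooth, projective, geometrically connected curve $X/\FF_q$ of genus $g$, and a point $\infty\in X(\FF_q)$. Write $K=\FF_q(X)$, and write $A$ for the ring of functions with no pole away from $\infty$. A Drinfeld $A$-module $\phi$ over a finite extension $L/K$ carries the canonical height $\hh$ of Denis~\cite{denis}, which is positive off the torsion submodule. This paper is about how small its positive values can be as both $\phi$ and $L$ vary.

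Ingram~\cite[Theorem~1.1]{ingram}, building on work of Ghioca~\cite{ghioca}, proved over a fixed field $L$ that non-torsion points satisfy
\[\hh(x)\geq\epsilon\max\{h(j_\phi), \deg(\Disc_{\phi/L})\},\]
where $j_\phi$ is the $j$-invariant and $\Disc_{\phi/L}$ the minimal discriminant. His constant $\epsilon$ depends on the rank and on the number of places at which the reduction is not potentially good, and he conjectured that the latter dependence can be removed \cite[Conjecture~1.3]{ingram}. This is the analogue of the conjecture of Lang and Silverman. Over function fields of characteristic zero, that conjecture was proved for elliptic curves by Hindry and Silverman~\cite{hs}, and for abelian varieties by Looper and Yap~\cite{ly}. Gao and Gu~\cite{gg} gave a second proof, with constants polynomial in the genus.

Our main result gives Ingram's conjecture in a form which is uniform in the field. Let $L_s$ be the separable closure of $K$ in $L$, and let $\mathfrak{d}$ be the discriminant of $L_s/K$, as a divisor on $X$ (so the place $\infty$ is included). We set
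\[\rd(L)=q^{\deg(\mathfrak{d})/[L_s:K]}\qquad\text{and}\qquad D_L=\max\{q, \rd(L)\},\]
and call $\rd(L)$ the \emph{root discriminant} of $L$. Heights and degrees are normalized relative to $K$, and logarithms are to the base $q$.

\begin{theorem}\label{th:main}
For every $r\geq 1$ there is an $\epsilon>0$, depending only on $A$ and $r$, with the following property. If $L/K$ is a finite extension, $\phi/L$ is a Drinfeld module of rank $r$, and $x\in\phi(L)$ is not torsion, then
\[\hh(x)\geq \frac{\epsilon}{D_L^{r(r+1)}(\log D_L)^r}\max\{1, h(j_\phi), \deg(\Disc_{\phi/L})\}.\]
\end{theorem}

The degree $[L:K]$ does not appear, so a single constant serves for all unramified extensions of a given field. Ingram's theorem also bounds the orders of torsion points. That part too comes out of the proof with no condition on the reduction (Corollary~\ref{cor:subspaces}), as predicted by Poonen~\cite[Conjecture~1]{poonenunif}.

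Dividing a point by $a\in A$ divides its height by $|a|_\infty^r$, and typically multiplies the root discriminant by about $|a|_\infty$. One might therefore expect the correct exponent in Theorem~\ref{th:main} to be $r$. Our second result shows that this expectation is wrong.

\begin{theorem}\label{th:sharp}
Let $A=\FF_q[T]$, let $r\geq 1$, and let $\kappa=\frac{q-1}{q+3}\,r(r+1)$. There are finite separable extensions $L/K$, Drinfeld modules $\phi/L$ of rank $r$, and non-torsion points $x\in\phi(L)$ for which $D_L^{\kappa}\,\hh(x)$ is arbitrarily small.
\end{theorem}

Letting $q$ grow, we see that in no rank can $r(r+1)$ be replaced by a smaller exponent valid for all $A$. For a fixed ring $\FF_q[T]$ the two theorems determine the best exponent up to the factor $(q+3)/(q-1)\leq 5$, so it always grows quadratically with the rank. We do not determine its exact value for fixed $q$. Nor do we treat the different question of the best dependence on $[L:K]$, which contains the Lehmer problem for Drinfeld modules.

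Once $\phi$ is large compared with the root discriminant, the field plays no role in the constant at all.

\begin{theorem}\label{th:linear}
For every $r\geq 1$ and $\epsilon>0$ there is a $C$, depending only on $A$, $r$, and $\epsilon$, such that all $L$, $\phi$, and $x$ as in Theorem~\ref{th:main} satisfy
\[\max\{h(j_\phi), \deg(\Disc_{\phi/L})\}\leq (1+\epsilon)\log\rd(L)+C\hh(x)+C.\]
\end{theorem}

As an application, we remove the integrality condition from Ingram's theorem on specializations \cite[Theorem~1.5]{ingram}.

\begin{corollary}\label{cor:fams}
Let $S$ be a curve over a finite extension $K'$ of $K$, let $\phi/K'(S)$ be a Drinfeld module of rank $r$ with non-constant $j$-invariant, and let $x\in\phi(K'(S))$. Let $L/K'$ be finite, and let $\beta\in S(L)$ be a point at which $\phi$ specializes to a Drinfeld module of rank $r$, and $x$ to a non-torsion point. Then the submodule generated by $x_\beta$ has index $O(D_L^{2r+1}(\log D_L)^2)$ in its saturation in $\phi_\beta(L)$, with an implied constant independent of $L$ and $\beta$.
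\end{corollary}

The proofs do not use local heights. We arrange a space of small points as the coordinates of one vector $\xx$, and study the heights of the subspaces spanned by $\xx$ and its first few Frobenius twists. At the bad and infinite places, the derivative of $\xx$ lies very close to these subspaces, and the product formula then forces $L$ to have large genus. To prove Theorem~\ref{th:sharp}, we build fields in which the derivative of $\xx$ lies in one of these subspaces. We do this by cutting curves out of a purely inseparable cover of the space of pairs $(\phi, x)$. Differentiating a point in order to bound a height by a discriminant is a classical device; see Kim~\cite{kim} for curves in characteristic $p$. Inseparable covers are also a known source of points with unexpectedly small discriminant; see Gasbarri~\cite{gasbarri}.

Section~\ref{sec:prelims} fixes notation, and Section~\ref{sec:local} contains the local estimates. Theorems~\ref{th:main} and~\ref{th:linear} are proved in Section~\ref{sec:global}. In Section~\ref{sec:families} we turn to families, and prove Theorem~\ref{th:sharp} and Corollary~\ref{cor:fams}.

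\section{Notation and preliminaries}
\label{sec:prelims}

\subsection{Heights and valuations}
Let $p$ be the characteristic. In Section~\ref{sec:families} we will need imperfect constant fields, so we let $k\supseteq\FF_q$ be any field, and let $L$ be a finite extension of $k(X)$. The results of the introduction concern the case $k=\FF_q$.

Let $\Gamma_L$ be the regular projective curve over $k$ with function field $L$. For a closed point $v$, with local ring $\Ocal_v$ and residue field $k(v)$, set
\[|x|_v=q^{-\ord_v(x)}\qquad\text{and}\qquad n_v=\frac{[k(v):k]}{[L:k(X)]}.\]
Then $\sum n_v\log|x|_v=0$ for $x\in L^*$. We call $v$ \emph{infinite} if it lies above $\infty$, and \emph{finite} otherwise. For non-zero $a\in A$ we have $\sum n_v\log^+|a|_v=\deg(a)=\log|a|_\infty$.

If $\omega$ is the dualizing sheaf of $\Gamma_L/k$, put
\[\delta(L)=\frac{\deg_k\omega}{[L:k(X)]}=\frac{-2\chi_k(\Ocal_{\Gamma_L})}{[L:k(X)]}.\]
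When $L/k(X)$ is separable, with different $\mathfrak{D}$, the Hurwitz formula reads
\begin{equation}\label{eq:hurwitz}
\delta(L)=2g-2+\sum_v n_v\ord_v(\mathfrak{D}).
\end{equation}
Suppose that $k=\FF_q$. Then $\delta(L_s)=2g-2+\log\rd(L)$. A power of Frobenius maps $L$ isomorphically onto $L_s$, so $\delta(L)=\delta(L_s)/[L:L_s]$. Hence, whether or not $L/K$ is separable,
\begin{equation}\label{eq:deltard}
\delta(L)\leq \log\rd(L)+2g.
\end{equation}

\subsection{Heights of subspaces}
Let $\|\cdot\|_v$ be the maximum norm. Following Schmidt~\cite{schmidt}, the height of a subspace $U\subseteq L^N$ with basis $\yy_1, \dots, \yy_d$ is
\[h(U)=\sum_v n_v\log\|\yy_1\wedge\cdots\wedge\yy_d\|_v\geq 0.\]
It is unchanged by finite extension of $L$. The subbundle of $\Ocal_{\Gamma_L}^N$ with generic fibre $U$ has degree $-[L:k(X)]h(U)$. Write $\dist_v(\yy, U)=\min\{\|\yy-\mathbf{u}\|_v:\mathbf{u}\in U\}$. Computing at each place with a basis of the direct summand $U\cap\Ocal_v^N$ of $\Ocal_v^N$, one finds that
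\begin{equation}\label{eq:addvector}
h(U+L\yy)=h(U)+\sum_v n_v\log\dist_v(\yy, U)\qquad\text{for }\yy\notin U.
\end{equation}
In particular, $h(U+L\yy)\leq h(U)+h(L\yy)$.

For $i\in\ZZ$, let $\yy^{(i)}$ be obtained by raising each coordinate of $\yy$ to the power $q^i$, and let $U^{(i)}$ be the span of the $\yy^{(i)}$ with $\yy\in U$. When $i<0$ these are defined over a purely inseparable extension. We have $h(U^{(i)})=q^ih(U)$.

Given a finite $\FF_q$-subspace $V\subseteq L$ of dimension $N$, we always write $\xx\in L^N$ for a vector whose coordinates are a basis of $V$, and
\[E_n=\langle \xx, \xx^{(1)}, \dots, \xx^{(n-1)}\rangle\subseteq L^N.\]
The Moore determinant of $\FF_q$-independent elements is non-zero \cite[\S1.3]{goss}, so $\dim E_n=n$ for $0\leq n\leq N$. For $1\leq n\leq N$, equation \eqref{eq:addvector} gives
\begin{equation}\label{eq:nu}
\nu_n:=q\,h(E_{n-1})-h(E_n)=-\sum_v n_v\log\dist_v\big(\xx, E_{n-1}^{(1)}\big).
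\end{equation}

\subsection{Drinfeld modules}
Fix, once and for all, a non-constant $T\in A$ such that $K/\FF_q(T)$ is separable. Let $\phi/L$ be a Drinfeld $A$-module of rank $r$, relative to the inclusion $A\subseteq L$. With $\tau(x)=x^q$ and $R=r\deg(T)$, write
\[\phi_T=a_0+a_1\tau+\cdots+a_R\tau^R,\qquad a_0=T,\quad a_R\neq 0.\]
For each place $v$ we set $t_v=\log^+|T|_v$ and
\[\mu_v=\max_{1\leq i\leq R}\frac{\log|a_i|_v}{q^i-1},\qquad c_v=-\frac{\log|a_R|_v}{q^R-1},\qquad j_v=\mu_v+c_v\geq 0.\]
The Green's function $G_v(x)=\lim q^{-Rn}\log^+|\phi_{T^n}(x)|_v$ satisfies
\[G_v(x+y)\leq\max\{G_v(x), G_v(y)\},\qquad G_v(\phi_a(x))=|a|_\infty^rG_v(x),\]
and $\hh=\sum n_vG_v$ (see \cite{poonen} or \cite[\S3]{ingram}). The triangle inequality gives
\begin{equation}\label{eq:Gupper}
G_v(x)\leq\log^+|x|_v+\max_{0\leq i\leq R}\log^+|a_i|_v.
\end{equation}
Replacing $(\phi, x)$ by $(\alpha\phi\alpha^{-1}, \alpha x)$ adds $\log|\alpha|_v$ to $c_v$, subtracts it from $\mu_v$, and leaves $j_v$ and $G_v(x)$ unchanged. For a finite set $V$ we write $G_v(V)=\max_{x\in V}G_v(x)$ and $\hh(V)=\sum n_vG_v(V)$.

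We will measure $\phi/L$ by the two $L$-isomorphism invariants
\[J=\sum_v n_vj_v=\sum_v n_v\mu_v\qquad\text{and}\qquad H=\sum_v n_v\lceil\mu_v\rceil,\]
so that $0\leq J\leq H$. Since $\lceil e\mu\rceil\leq e\lceil\mu\rceil$ for integers $e\geq 1$, extending $L$ cannot increase $H$.

Ingram's invariants are defined as follows, for $k=\FF_q$. Fix non-constant generators $T_1, \dots, T_m$ of the $\FF_q$-algebra $A$. Let $j_{\phi, v}$ be the largest of the numbers $j_v$ formed with $T_1, \dots, T_m$ in place of $T$; the term $c_v$ is the same for all of these. Then $h(j_\phi)=\sum n_vj_{\phi, v}$. For finite $v$, let $\Disc_{\phi, v}$ be the least value of $c_v$ on a $v$-integral model of $\phi$ over the completion of $L$. Then $\deg(\Disc_{\phi/L})$ is the sum of the $n_v\Disc_{\phi, v}$ over finite places.

\begin{lemma}\label{lem:compare}
If $k=\FF_q$, then $\max\{h(j_\phi), \deg(\Disc_{\phi/L})\}\leq H+2\sum_i\deg(T_i)$.
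\end{lemma}

\begin{proof}
At a finite place we have $j_{\phi, v}=j_v$, by \cite[Lemma~3.4]{ingram} (proved in \cite{julia}). So a model is $v$-integral exactly when $\mu_v\leq 0$, and therefore $\Disc_{\phi, v}=c_v+\lceil\mu_v\rceil$. The numbers $c_v+\lceil\mu_v\rceil$ are non-negative at all places, and their weighted sum is $H$. Thus $\deg(\Disc_{\phi/L})\leq H$.

Let $b\in A$ be non-constant, and write $\phi_b=\sum b_n\tau^n$. Comparing coefficients in $\phi_b\phi_T=\phi_T\phi_b$ gives
\begin{equation}\label{eq:commute}
(T^{q^n}-T)b_n=\sum_{i\geq 1}\left(a_ib_{n-i}^{q^i}-b_{n-i}a_i^{q^{n-i}}\right).
\end{equation}
At an infinite place, conjugate over $\overline{L}$ so that $\mu_v=0$. Induction on $n$ then gives $|b_n|_v\leq|b|_v^{q^n}$. Hence $j_{\phi, v}\leq j_v+2\sum_i\log|T_i|_v$ there, and we sum over all places.
\end{proof}

\section{Drinfeld modules over local fields}
\label{sec:local}

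In this section we fix one place $v$, and an extension $|\cdot|$ of $|\cdot|_v$ to $\overline{L}$. The first lemma is standard.

\begin{lemma}\label{lem:size}
For all $x\in\overline{L}$,
\[\log|x|\leq c_v+\max\left\{j_v+\frac{t_v}{q^R-1},\ G_v(x)\right\}.\]
\end{lemma}

\begin{proof}
After a conjugation we may assume that $a_R=1$, so $c_v=0$. For $0<i<R$ we have $\log|a_i|\leq(q^i-1)j_v\leq(q^R-q^i)j_v$. If $\log|x|>j_v+t_v/(q^R-1)$, it follows that $|\phi_T(x)|=|x|^{q^R}>|x|$. By induction, $G_v(x)=\log|x|$.
\end{proof}

The next lemma is the only place where the reduction of $\phi$ enters the argument.

\begin{lemma}\label{lem:dist}
Let $V\subseteq L$ have dimension $N$, let $1\leq n\leq N$, let $\ell=\lfloor(n-1)/R\rfloor$, and let $0\leq i\leq\ell$. Then
\[-\log\dist_v\big(\xx, E_{n-1}^{(1)}\big)\geq\lceil\mu_v\rceil+(\ell-i-1)t_v-q^{R-i}\big(2j_v+q^nG_v(V)\big).\]
\end{lemma}

\begin{proof}
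Put $\sigma=q^{-i}(2j_v+q^nG_v(V))$, and consider the disk
\[B=\{y\in\overline{L}:\log|y|\leq\sigma-\mu_v-(\ell-i-1)t_v\}.\]
We claim that $V\subseteq B+\phi[T^\ell]$. In proving this we may conjugate over $\overline{L}$ so that $\mu_v=0$. Then $c_v=j_v$, and one of $a_1, \dots, a_R$ is a unit.

Given $y\neq 0$, let $y'$ be a root of $\phi_T(Z)-y$ of least absolute value. From the factorization $\phi_T(Z)-y=-y\prod(1-Z/\rho)$, over the roots $\rho$, we see that $|a_e||y'|^{q^e}\leq|y|$ for all $e$. In particular,
\begin{equation}\label{eq:preimage}
\log^+|y'|\leq q^{-1}\log^+|y|\qquad\text{and}\qquad |y'|\leq|y|/|T|.
\end{equation}
For $y=0$ we take $y'=0$. Now let $x\in V$. By Lemma~\ref{lem:size}, the point $y=\phi_{T^\ell}(x)$ has $\log^+|y|\leq q^i\sigma+t_v$. Take $\ell$ successive preimages of $y$ as above. If $v$ is finite, use the first inequality of \eqref{eq:preimage} at every step. If $v$ is infinite, use it for $i$ steps, and use the second inequality for the remaining $\ell-i$. In both cases we arrive at a point $x'\in B$ with $\phi_{T^\ell}(x')=\phi_{T^\ell}(x)$, which proves the claim.

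Write $V=(V\cap B)\oplus W$. By the claim, $\dim W\leq R\ell\leq n-1$. The polynomial
\[f(Z)=Z\prod_{0\neq w\in W}(1-Z/w)\in L[Z]\]
is $\FF_q$-linear, with linear coefficient $1$ and degree at most $q^{n-1}$, so $f(\xx)\in\xx+E_{n-1}^{(1)}$. The non-zero elements of $W$ lie outside $B$, so $|f(y+w)|=|y|$ for $y\in B$ and $w\in W$. Every coordinate of $f(\xx)$ therefore lies in $B$. Consequently the integer
\[d=-\log\dist_v\big(\xx, E_{n-1}^{(1)}\big)-(\ell-i-1)t_v\]
satisfies $d\geq\mu_v-\sigma$.

It remains to see that $d\geq\lceil\mu_v\rceil-q^R\sigma$. This is clear unless $d<\mu_v$. In that case $\sigma\geq\mu_v-d\geq 1/(q^R-1)$, because $\mu_v$ has denominator at most $q^R-1$. Hence $d\geq\lceil\mu_v\rceil-1-\sigma\geq\lceil\mu_v\rceil-q^R\sigma$.
\end{proof}

\section{Drinfeld modules over global fields}
\label{sec:global}

We first sum the local estimates. The constant field $k$ is still arbitrary.

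\begin{lemma}\label{lem:heights}
With $V$, $n$, $\ell$, and $i$ as in Lemma~\ref{lem:dist}, we have
\begin{gather}
\nu_n\geq H+(\ell-i-1)\deg(T)-q^{R-i}\big(2J+q^n\hh(V)\big),\label{eq:nulower}\\
h(E_n)\leq\frac{\ell+1}{q-1}\big(\deg(T)+q^RJ\big)+q^n\hh(V).\label{eq:Eupper}
\end{gather}
\end{lemma}

\begin{proof}
The first inequality follows from \eqref{eq:nu} and Lemma~\ref{lem:dist}. For the second, note that $\tau^b\phi_{T^a}$ has degree exactly $Ra+b$ in $\tau$. So the vectors $\phi_{T^a}(\xx)^{(b)}$ with $a\geq 0$, $0\leq b<R$, and $Ra+b<n$ form a basis of $E_n$. By Lemma~\ref{lem:size} and the product formula, the line through such a vector has height at most
\[q^b\left(J+\frac{\deg(T)}{q^R-1}\right)+q^{Ra+b}\hh(V).\]
Adding these bounds, and noting that $a\leq\ell$, gives \eqref{eq:Eupper}.
\end{proof}

Next we show that a derivation cannot agree with a short additive polynomial on a large space of points.

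\begin{lemma}\label{lem:zero}
Let $\partial$ be any derivation of $L$, let $n\geq 1$ and $m\geq 0$, and let $V=V'+\phi_T(V')$ for a finite $\FF_q$-subspace $V'\subseteq L$. Suppose that $(\partial\xx)^{(m)}\in E_{n+m}$, and that either
\begin{enumerate}
\item $\dim V'\geq n+m+R$, or
\item $m=0$, $\partial T=0$, and $\dim V'\geq n+R-1$.
\end{enumerate}
Then $\partial T=0$, and there is a scalar $c$ such that $\partial x=cx$ for all $x\in V$, and $\partial a_i=ca_i$ for $1\leq i\leq R$.
\end{lemma}

\begin{proof}
By hypothesis there is an operator $P=\sum_{-m\leq i<n}p_i\tau^i$, with coefficients in $\overline{L}$, such that $\partial x=P(x)$ on $V$. Put $\phi_T^\partial=\sum_{i=0}^R(\partial a_i)\tau^i$. Since $\partial(\phi_T(x))=T\partial x+\phi_T^\partial(x)$, the operator
\[\Theta=P\phi_T-TP-\phi_T^\partial\]
vanishes on $V'$. It involves only the powers $\tau^i$ with $-m\leq i\leq n+R-1$, and in case (2) only those with $1\leq i\leq n+R-1$. If it were non-zero, its kernel would have dimension at most $n+m+R-1$ in case (1), and at most $n+R-2$ in case (2). So $\Theta=0$.

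If the lowest term of $P$ had degree $i<0$, the coefficient of $\tau^i$ in $\Theta$ would be $p_i(T^{q^i}-T)\neq 0$. If the highest term had degree $i>0$, the coefficient of $\tau^{i+R}$ would be $p_ia_R^{q^i}\neq 0$. So $P$ is a scalar $c$, and $\phi_T^\partial=c(\phi_T-T)$.
\end{proof}

For the rest of this section, $k=\FF_q$.

\begin{lemma}\label{lem:derivative}
Let $u\in L\setminus L^p$ and $\partial=d/du$. If $n\geq 1$, $m\geq 0$, and $(\partial\xx)^{(m)}\notin E_{n+m}$, then
\[\nu_n\leq\delta(L)+q^{-m}h(E_{n+m}).\]
\end{lemma}

\begin{proof}
Let $\pi$ be a uniformizer at $v$. Choose $\yy\in\xx+E_{n-1}^{(1)}$ of least norm, and write $\yy=\pi^e\yy_0$ with $\|\yy_0\|_v=1$. Since $\partial$ kills $q$th powers and $\yy_0\in E_n$, we have
\[\partial\xx\equiv\partial\yy\equiv\pi^e\partial\yy_0\pmod{E_n}.\]
The derivation $d/d\pi$ preserves $\Ocal_v$, so $\log\|\partial\yy_0\|_v\leq\log|\partial\pi|_v=\ord_v(du)$. Hence
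\[\log\dist_v(\partial\xx, E_n)\leq\ord_v(du)+\log\dist_v\big(\xx, E_{n-1}^{(1)}\big).\]
As $E_n^{(m)}\subseteq E_{n+m}$, the distance from $(\partial\xx)^{(m)}$ to $E_{n+m}$ is at most $\dist_v(\partial\xx, E_n)^{q^m}$. Now $\sum n_v\ord_v(du)=\delta(L)$, and so \eqref{eq:addvector} and \eqref{eq:nu} give
\[0\leq h\big(E_{n+m}+L(\partial\xx)^{(m)}\big)\leq h(E_{n+m})+q^m(\delta(L)-\nu_n).\qedhere\]
\end{proof}

Theorems~\ref{th:main} and~\ref{th:linear} are both consequences of the following inequality.

\begin{theorem}\label{th:general}
For every $r\geq 1$ and $0<\epsilon<1$ there is a $C$, depending only on $A$, $r$, and $\epsilon$, with the following property. Let $L/K$ be finite, let $\phi/L$ have rank $r$, let $n\geq 1$, and let $V'\subseteq L$ be a finite $\FF_q$-subspace with $\#V'\geq Cnq^n$. Then
\[(1-\epsilon)H+\frac{n}{r}\leq\log\rd(L)+Cq^n\max_{x\in V'}\hh(x)+C.\]
\end{theorem}

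\begin{proof}
Conjugating over $L$, we may assume that $1\in V'$. By \eqref{eq:commute}, $\phi$ is defined over the field generated over $K$ by $V'$ and the $a_i$. Replacing $L$ by this subfield does not increase $\rd(L)$ or decrease $H$, so we do so.

Fix $i$ with $2q^{R-i}\leq\epsilon/2$. We may assume that $n>Ri$, since the statement for smaller $n$ follows from that for $n=Ri+1$ on enlarging $C$. Let $m$ be the least integer with $q^m\geq C_1n$. Here $C_1\geq 1$ depends only on $q$, $R$, and $\epsilon$, and is large enough to ensure that
\[(n+m)q^{R-m}\leq\epsilon/2.\]
If $C\geq q^{R+1}C_1$, then $\dim V'\geq n+m+R$.

Let $V=V'+\phi_T(V')$, and let $\partial$ be as in Lemma~\ref{lem:derivative}. Suppose that $(\partial\xx)^{(m)}\in E_{n+m}$. Then Lemma~\ref{lem:zero} applies, and $c=\partial(1)=0$. So $\partial$ kills $T$, the $a_i$, and $V'$. Since $K/\FF_q(T)$ is separable, it kills all of $L$, which is absurd. We may therefore apply Lemma~\ref{lem:derivative}. Together with \eqref{eq:Eupper} for $E_{n+m}$, it gives
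\[\nu_n\leq\delta(L)+\frac{\epsilon}{2}\big(\deg(T)+H\big)+q^n\hh(V).\]
On the other hand, $\ell\geq n/R-1$, and so \eqref{eq:nulower} gives
\[\nu_n\geq\left(1-\frac{\epsilon}{2}\right)H+\frac{n}{r}-(i+2)\deg(T)-q^n\hh(V).\]
Comparing these, and using \eqref{eq:deltard}, we obtain
\[(1-\epsilon)H+\frac{n}{r}\leq\log\rd(L)+2q^n\hh(V)+2g+(i+3)\deg(T).\]

Finally, $\hh(V)\leq q^R\hh(V')$. When $G_v(V')>0$, the points of $V'$ at which $G_v$ is not maximal form a proper subspace. So at every place the mean of $G_v$ over $V'$ is at least $\frac12G_v(V')$. Summing over places gives $\hh(V')\leq 2\max_{x\in V'}\hh(x)$.
\end{proof}

\begin{corollary}\label{cor:subspaces}
There is a $C'\geq 1$, depending only on $A$ and $r$, such that every $\FF_q$-subspace of $L$ with at least $C'D_L^r\log D_L$ elements contains a point $x$ with
\[\hh(x)\geq\frac{1+H}{C'D_L^r}.\]
In particular, $\#\phi^{\mathrm{Tors}}(L)<C'D_L^r\log D_L$.
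\end{corollary}

\begin{proof}
Apply Theorem~\ref{th:general} with $\epsilon=1/2$ and $n=\lceil r(\log D_L+C+1)\rceil$. Then $q^n=O(D_L^r)$ and $n=O(\log D_L)$, and the conclusion implies that $1+H/2\leq Cq^n\max\hh(x)$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{th:main} and~\ref{th:linear}]
For an integer $s\geq 0$, let $V_s=\{\phi_a(x):|a|_\infty\leq q^s\}$. Since $x$ is not torsion, the Riemann--Roch theorem gives $\#V_s\geq q^{s-g}$. Every point of $V_s$ has canonical height at most $q^{rs}\hh(x)$.

Let $s$ be least with $q^{s-g}\geq C'D_L^r\log D_L$. By Corollary~\ref{cor:subspaces},
\[\big(q^{g+1}C'D_L^r\log D_L\big)^r\,\hh(x)\geq\frac{1+H}{C'D_L^r}.\]
With Lemma~\ref{lem:compare}, this proves Theorem~\ref{th:main}.

If instead we apply Theorem~\ref{th:general} to $V_s$, with $n=1$ and $s$ least such that $q^{s-g}\geq Cq$, we get
\[(1-\epsilon)H\leq\log\rd(L)+Cq^{rs+1}\hh(x)+C.\]
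Since $\epsilon$ is arbitrary, Theorem~\ref{th:linear} follows, again by Lemma~\ref{lem:compare}.
\end{proof}

\section{Drinfeld modules in families}
\label{sec:families}

The proof of Theorem~\ref{th:sharp} has three steps. We divide a generic point of a generic Drinfeld module by a large power of $T$. We then lower the genus of the resulting field by a purely inseparable extension in which $T$ does not become a $p$th power; this is possible because the constant field is imperfect. Finally, we specialize the parameters to algebraic functions of $T$ of very small height.

Until that proof is complete, $A=\FF_q[T]$, so $R=r$, and $O(1)$ denotes a quantity bounded in terms of $q$ and $r$. For a subspace $F$ of $\overline{L}^N$, we write $L(F)$ for the field generated over $L$ by the ratios of its Pl\"ucker coordinates.

\subsection{A generic division point}
Let $k_0=\overline{\FF}_q$, and let $k=k_0(b_1, \dots, b_{r-1}, z)$ be a rational function field in $r$ variables. Define $\phi/k(T)$ by
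\[\phi_T=T+b_1\tau+\cdots+b_{r-1}\tau^{r-1}+\tau^r.\]
Here $\mu_v=c_v=0$ at every place, so $H=J=0$. Fix an integer $e\geq 2$, and put
\[s=(r+1)e,\qquad n=re,\qquad N=n+r.\]
Choose $x$ with $\phi_{T^s}(x)=z$. Then $L_0=k(T, x)=k_0(T, b_1, \dots, b_{r-1}, x)$ is a rational function field in $r+1$ variables over $k_0$. Let $x_i=\phi_{T^i}(x)$, let $\xx=(x_0, \dots, x_{N-1})$, and let $V$ be the $\FF_q$-span of these $N$ independent elements.

\begin{lemma}\label{lem:generic}
We have $\delta(L_0)\leq(r+1)e$. For $n\leq n'<N$ we have
\[\nu_{n'}\geq e-O(1)\qquad\text{and}\qquad h(E_{n'})\leq\frac{e}{q-1}+O(1).\]
\end{lemma}

\begin{proof}
The polynomial $\phi_{T^s}(Z)-z$ is monic over $k[T]$, with derivative $T^s$. So $L_0/k(T)$ is separable, and the finite places contribute at most $s$ to the sum in \eqref{eq:hurwitz}. Let $\lambda^{q^r-1}=T$. Then $\phi_T(\lambda Z)=\lambda TQ(Z)$, where $Q$ is monic, is integral at infinity, and has derivative $1$. We have $Q(x_i/\lambda)=x_{i+1}/(\lambda T)$, and $x_s/\lambda=z/\lambda$ is integral at infinity. By descending induction, every $x_i/\lambda$ is integral there, and $L_0(\lambda)/k(\lambda)$ is \'etale above infinity. So $L_0/k(T)$ is tame above infinity, and those places contribute less than $1$. Thus $\delta(L_0)\leq s$.

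By \eqref{eq:Gupper} we have $\hh(z)\leq 1$, and hence
\[q^N\hh(V)\leq q^{N+r(N-1)-rs}=q^{r^2}.\]
The remaining claims follow from Lemma~\ref{lem:heights} with $i=0$, since $\lfloor(n'-1)/r\rfloor$ is $e-1$ or $e$.
\end{proof}

\subsection{An inseparable tower}
For $0\leq j\leq r$, set
\[F_j=E_{n+j-1}^{(-j)}=\big\langle\xx^{(-j)}, \dots, \xx^{(n-2)}\big\rangle.\]
This subspace has codimension $r+1-j$, and $F_0=E_{n-1}$. For $j\geq 1$, put $L_j=L_{j-1}(F_j)$. The space $F_j^{(1)}=F_{j-1}+\langle\xx^{(n-1)}\rangle$ is defined over $L_{j-1}$. So $F_j/F_{j-1}$ is a point of a projective space of dimension $r+1-j$ over $L_{j-1}$, and the $q$th powers of its affine coordinates lie in $L_{j-1}$. It follows that
\begin{equation}\label{eq:degrees}
[L_j:L_{j-1}]\leq q^{r+1-j}.
\end{equation}

\begin{lemma}\label{lem:tower}
Equality holds in \eqref{eq:degrees} for $1\leq j\leq r$. The extension $L_r/k(T, F_r)$ is separable, and $dT\neq 0$ in $\Omega_{L_r/k_0}$.
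\end{lemma}

\begin{proof}
Let $U$ be the space of vectors whose first $n-1$ coordinates vanish. It has dimension $r+1$, and is complementary to $E_{n-1}$ by the non-vanishing of the Moore determinant. Let $f\in L_0[Z]$ be the $\FF_q$-linear polynomial of degree $q^{n-1}$ which vanishes at $x_0, \dots, x_{n-2}$ and has $f(x_{n-1})=1$. Its linear coefficient is non-zero, and
\[\xi=f(\xx)=(0, \dots, 0, 1, \xi_1, \dots, \xi_r)\in U\cap E_n.\]

Let $\partial$ be a derivation of $L_0$ killing $T, \xi_1, \dots, \xi_r$. Differentiating $\xi=f(\xx)$ shows that $\partial\xx\in E_n$. Apply case (2) of Lemma~\ref{lem:zero}, with $V'$ spanned by $x_0, \dots, x_{N-2}$. Since $a_r=1$ we get $c=0$, so $\partial$ kills $x$ and the $b_i$, and $\partial=0$. Therefore $L_0$ is finite and separable over $k_0(T, \xi_1, \dots, \xi_r)$. In particular, $T, \xi_1, \dots, \xi_r$ are algebraically independent.

For $1\leq j\leq r$, let $W_j=\langle\xi^{(-1)}, \dots, \xi^{(-j)}\rangle$. The vector $\xi^{(-j)}$ lies in $F_j$ but not in $F_{j-1}$, so $F_j=E_{n-1}\oplus W_j$ and $W_j=F_j\cap U$. Any $r+1$ consecutive twists of $\xi$ form a basis of $U$, so $W_j=W_{j+1}\cap W_{j+1}^{(1)}$ for $j<r$. Hence $L_r=L_0M$, where $M=k_0(W_r)$. The field $M$ contains $k_0(W_1)=k_0(\xi_1^{1/q}, \dots, \xi_r^{1/q})$, and is purely inseparable over it.

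To find the degree, give $U$ the standard bilinear form, and consider the rational self-map
\[\alpha(\Lambda)=\big(\Lambda+\Lambda^{(1)}+\cdots+\Lambda^{(r-1)}\big)^\perp\]
of the space $\PP^r$ of lines in $U$. Both $W_r^\perp$ and $W_1$ are generic points of $\PP^r$ over $k_0$, and
\[\alpha(W_r^\perp)=W_1,\qquad\alpha(W_1)=(W_r^\perp)^{(r-1)}.\]
So $\alpha\circ\alpha$ raises coordinates to the power $q^{r-1}$, and has degree $q^{r(r-1)}$. Thus $[M:k_0(W_1)]=\deg\alpha=q^{r(r-1)/2}$, and
\[[M:k_0(\xi_1, \dots, \xi_r)]=q^{r(r+1)/2}.\]
Since $L_0$ is separably generated over $k_0(\xi_1, \dots, \xi_r)$, it is linearly disjoint from $M$. So $[L_r:L_0]=q^{r(r+1)/2}$, which forces equality in \eqref{eq:degrees} for every $j$. Finally, $L_r$ is finite and separable over $M(T)\subseteq k(T, F_r)$, and $T$ is transcendental over $M$. This gives the last two claims.
\end{proof}

\begin{lemma}\label{lem:genusdrop}
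We have $\delta(L_r)\leq\left(1+2\,\dfrac{1-q^{-r}}{q-1}\right)e+O(1)$.
\end{lemma}

\begin{proof}
Fix $j\geq 1$, and write $c=r+1-j$ and $\Gamma=\Gamma_{L_{j-1}}$. Let $\mathcal{F}_{j-1}\subseteq\Ocal_\Gamma^N$ be the subbundle with generic fibre $F_{j-1}$. Let $P\to\Gamma$ be the bundle of lines in $\Ocal_\Gamma^N/\mathcal{F}_{j-1}$, with relative tangent bundle $\mathcal{T}$. The relative $q$-power Frobenius $P\to P^{(1)}$ is finite and flat of degree $q^c$. The line $F_j^{(1)}/F_{j-1}^{(1)}$ extends to a section of $P^{(1)}\to\Gamma$, and we let $\Gamma'\subseteq P$ be the scheme-theoretic preimage of this section.

Then $\Gamma'$ is finite and flat of degree $q^c$ over $\Gamma$. Its generic fibre has a point with residue field $L_j$, which has degree $q^c$ by Lemma~\ref{lem:tower}. So $\Gamma'$ is an integral curve with normalization $\Gamma_{L_j}$. It is a local complete intersection in $P$. Its normal bundle is the pull-back of the relative tangent bundle of $P^{(1)}$, and so has determinant $(\det\mathcal{T})^{\otimes q}$. By adjunction,
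\[\omega_{\Gamma'}=\big(\omega_\Gamma\otimes(\det\mathcal{T})^{\otimes(q-1)}\big)\big|_{\Gamma'}.\]
On $\Gamma_{L_j}$ the bundle $\mathcal{T}$ becomes $\mathcal{H}om(\mathcal{F}_j/\mathcal{F}_{j-1}, \Ocal^N/\mathcal{F}_j)$, where $\mathcal{F}_j$ is the subbundle with generic fibre $F_j$. Its degree, divided by $[L_j:k(T)]$, is
\[h(F_j)-c\big(h(F_{j-1})-h(F_j)\big)=q^{-j}\big(h(E_{n+j-1})-c\,\nu_{n+j-1}\big).\]
Normalizing a curve does not decrease $\chi_k(\Ocal)$. So, by Lemma~\ref{lem:generic},
\[\delta(L_j)\leq\delta(L_{j-1})+q^{-j}\big(1-(q-1)(r+1-j)\big)e+O(1).\]

Put $\Sigma=\sum_{j=1}^rq^{-j}=(1-q^{-r})/(q-1)$. Then
\[\sum_{j=1}^r(q-1)q^{-j}(r+1-j)=\sum_{j=1}^r(1-q^{-j})=r-\Sigma.\]
Summing over $j$, and using $\delta(L_0)\leq(r+1)e$, gives $\delta(L_r)\leq(1+2\Sigma)e+O(1)$.
\end{proof}

\subsection{Specialization}
We use Bertini's theorem in the following form \cite[Th\'eor\`emes~6.3 and~6.10]{jouanolou}. Let $\psi$ be a morphism from an irreducible variety $Y$, over an algebraically closed field, to a projective space, with $\dim\psi(Y)>r$. Then the preimage of a general linear subspace of codimension $r$ is irreducible. It is smooth wherever $Y$ is smooth and $\psi$ is unramified.

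\begin{proof}[Proof of Theorem~\ref{th:sharp}]
The point $[1:b_1:\cdots:b_{r-1}:z]$, the function $T$, and the hyperplane $F_r$ define an $L_r$-valued point of $\PP^r\times\PP^1\times\PP^{N-1}$. Let $Y$ be the normalization in $L_r$ of its closure over $k_0$. This is a normal projective variety of dimension $r+1$. The generic fibre of $Y\to\PP^r$ is $\Gamma_{L_r}$, and the canonical class $K_Y$ restricts to the dualizing sheaf of that curve. Let $B_1, B_2, B_3$ be the pull-backs of the three hyperplane classes, and let $d=[L_r:k(T)]$. Intersecting with $B_1^r$ computes degrees on the generic fibre, so
\[B_1^{r+1}=0,\quad B_2\cdot B_1^r=d,\quad B_3\cdot B_1^r=d\,h(F_r),\quad K_Y\cdot B_1^r=d\,\delta(L_r).\]

For an integer $\gamma\geq 1$, put $B=\gamma B_1+B_2+B_3$. The corresponding Segre--Veronese embedding of the product gives a finite morphism from $Y$ to a projective space. This morphism is generically unramified, by Lemma~\ref{lem:tower}. Let $Z\subseteq Y$ be the preimage of a general linear subspace of codimension $r$. Then $Z$ is an irreducible, generically smooth curve. It avoids any prescribed closed set of codimension at least two, and meets any prescribed prime divisor in a non-empty finite set. In particular, $Z$ is a complete intersection in the smooth locus of $Y$, and so it is integral. The functions $T$, $b_i$, $z$, and $x$ restrict to $Z$. Also $dT|_Z\neq 0$, because $dT\neq 0$ on $Y$, and the curves of this family through a general point of $Y$ have arbitrary tangent direction there.

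The curve $Z$ and these functions are defined over some finite field. Let $L$ be the function field of $Z$ over that field. Then $L/K$ is finite and separable. By restriction we obtain a Drinfeld module $\phi/L$ of rank $r$, and points $x, z\in\phi(L)$ with $\phi_{T^s}(x)=z$.

We check that $x$ is not torsion. Some prime divisor of $Y$ above $T=\infty$ dominates $\PP^r$, and $Z$ meets it outside any prescribed proper closed subset. So $L$ has an infinite place $v$ at which the $b_i$ and $z$ are integral, and $z(z+1)$ is a unit. There $c_v=j_v=0$ and $|\phi_{T^2}(z)|_v=|T|_v^{q^r}$; the factor $z+1$ is needed only when $q^r=2$. By Lemma~\ref{lem:size}, $G_v(z)>0$.

Now let $\gamma\to\infty$, with $e$ fixed. By adjunction,
\[\delta(L)\leq\frac{(K_Y+rB)\cdot B^r}{B_2\cdot B^r}\longrightarrow\delta(L_r)+r(r+1)\big(1+h(F_r)\big).\]
The height of $[1:b_1:\cdots:b_{r-1}:z]\in\PP^r(L)$ is $(B_1\cdot B^r)/(B_2\cdot B^r)$, which tends to $0$. So for large $\gamma$, inequality \eqref{eq:Gupper} gives $\hh(z)\leq 2$, and hence
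\[0<\hh(x)\leq 2q^{-r(r+1)e}.\]
By Lemma~\ref{lem:generic}, $h(F_r)=q^{-r}h(E_{N-1})\leq q^{-r}e/(q-1)+O(1)$. Since $\log\rd(L)=\delta(L)+2$, Lemma~\ref{lem:genusdrop} gives, for large $\gamma$,
\[\log D_L\leq\rho e+O(1),\qquad\text{where}\quad\rho=1+\frac{2+(r^2+r-2)q^{-r}}{q-1}.\]
We have $r^2+r-2<2^{r+1}$ for every $r\geq 1$, so $\rho<(q+3)/(q-1)$, that is, $\kappa\rho<r(r+1)$. Hence $D_L^\kappa\hh(x)\to 0$ as $e\to\infty$.
\end{proof}

We finish with the application stated in the introduction, in which $A$ is again arbitrary.

\begin{proof}[Proof of Corollary~\ref{cor:fams}]
Let $h_S\geq 0$ be a height attached to an ample divisor on a projective model of $S$. By \eqref{eq:Gupper}, and because $j_\phi$ is non-constant,
\[\hat{h}_{\phi_\beta}(x_\beta)\ll 1+h_S(\beta)\ll\max\{1, h(j_{\phi_\beta})\}.\]
Modulo torsion, the saturation of $Ax_\beta$ is an $A$-module $I$ with $A\subseteq I\subseteq K$, in which $x_\beta$ corresponds to $1$. A point corresponding to $a\in I$ has height $|a|_\infty^r\hat{h}_{\phi_\beta}(x_\beta)$. By Theorem~\ref{th:main}, every non-zero $a\in I$ has $|a|_\infty\geq\eta$, for some $\eta\leq 1$ with $\eta^{-1}\ll D_L^{r+1}\log D_L$. So $I/A$ injects into
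\[K_\infty/\big(A+\{a:|a|_\infty<\eta\}\big),\]
which has $O(\eta^{-1})$ elements because $K_\infty/A$ is compact. The index in question is $(I:A)\cdot\#\phi_\beta^{\mathrm{Tors}}(L)$, and Corollary~\ref{cor:subspaces} bounds the second factor.
\end{proof}

\end{document}
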